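\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\w}{\mathrm{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\title[Weak type estimates for operators and functions]{Weak type estimates for Schatten class operators and matrix-valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

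\begin{document}

\begin{abstract}
We prove that H\"ormander--Mikhlin--Schur multipliers map the trace class into the weak trace class, which solves a problem recorded by Parcet. Luef and Samuelsen showed that estimates pass between Schatten class operators and functions when the spectrum is compact, and we carry this principle to the weak $L^1$ endpoint. We deduce that an $L^2$-bounded convolution operator satisfying H\"ormander's kernel condition is of weak type $(1,1)$ on matrix-valued functions, uniformly in the size of the matrices. We also obtain a local weak type H\"ormander--Mikhlin theorem on the von Neumann algebra of every unimodular Lie group.
\end{abstract}
\maketitle

\section{Introduction}

The weak type $(1,1)$ inequality is the basic endpoint estimate for singular integrals. H\"ormander \cite{Hor} proved it for convolution with any distribution $K$ on $\R^n$ which is locally integrable away from the origin and satisfies
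\begin{equation}\label{eq:H}
\|\widehat K\|_\infty\le H,\qquad \sup_{y\ne0}\int_{|x|\ge2|y|}|K(x-y)-K(x)|\,dx\le H.
\end{equation}
For operators and matrix-valued functions, the measure of a level set is replaced by a count of singular values. The classical proof then breaks down, because the stopping time projections do not commute with the function.

Parcet \cite{Par09} obtained the inequality for matrix-valued functions and H\"older continuous kernels, and Cadilhac \cite{Cad} simplified the argument. Cadilhac, Conde-Alonso and Parcet \cite{CCP} weakened the hypothesis to an $L^2$ variant of \eqref{eq:H}, see also \cite{HLX}. Recent work treats rough singular integrals \cite{HWWX} and Bochner--Riesz means at the critical index \cite{Lai}.

On the Schatten classes $\cS^p$ the counterpart of a Fourier multiplier is a Schur multiplier $S_M$, which multiplies the kernel of an operator by a function $M(x,y)$. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT1} proved that $S_M$ is completely bounded on $\cS^p(L^2(\R^n))$ for $1<p<\infty$ whenever
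\begin{equation}\label{eq:HMS}
|\partial_x^\gamma M(x,y)|+|\partial_y^\gamma M(x,y)|\le C|x-y|^{-|\gamma|},\qquad |\gamma|\le[n/2]+1.
\end{equation}
At $p=1$, weak type estimates are known for special symbols. The best known case is that of divided differences, where Caspers, Potapov, Sukochev and Zanin \cite{CPSZ} resolved the Nazarov--Peller conjecture.

Parcet's survey \cite[Remark 1.3]{Par25} singles out two open problems in this theory. One is the weak type $(1,1)$ inequality under \eqref{eq:HMS}, with a view to applications in group von Neumann algebras. The other is whether H\"ormander's condition suffices for matrix-valued functions. We solve the first problem, and we solve the second for convolution operators.

Our starting point is the work of Luef and Samuelsen \cite{LS}, who showed that Fourier restriction for Schatten class operators is equivalent to Fourier restriction for functions on phase space. They move between the two settings by means of a window, at a cost controlled by the Werner--Young inequality \cite{Wer}. When the spectrum is compact the window can be removed again, since its ambiguity function stays away from zero there. We use this idea to turn questions about Fourier multipliers into questions about Schatten classes, where we answer them all with one theorem. Young's inequality and duality are not available in weak $L^1$, so we remove the window by a count of dimensions.

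We write $N(t;x)$ for the trace of the spectral projection of $|x|$ on $(t,\infty)$, and $\|x\|_{1,\infty}=\sup_{t>0}tN(t;x)$. For a Schur or Fourier multiplier $T$, we denote by $\|T\|_\w$ the least constant in
\[
\|Tx\|_{1,\infty}\le C\|x\|_1,\qquad x\in L^1\cap L^2,
\]
where $x$ has coefficients in the algebra $\M_\ell$ of $\ell\times\ell$ matrices and $\ell$ is arbitrary. Let $G$ be a second countable unimodular locally compact group. The operator $L_f$ has kernel $f(gh^{-1})$, and the Fourier multiplier with symbol $m$ is $T_mL_f=L_{mf}$. The transfer principle reads as follows.

\begin{theorem}\label{thm:transfer}
Let $\Omega,U\subset G$ be compact, with $e\in\Omega$ and $|U|>0$, and put $V=\Omega^{-1}U$.
\begin{enumerate}[a)]
\item If $f\in L^2(G;\M_\ell)$ vanishes outside $\Omega$, then for all $t>0$,
\[
N\Big(t\sqrt{2|V|/|U|}\,;L_f\Big)\le\frac{2}{|U|}\,N(t;1_UL_f1_V).
\]
\item If $m\in L^\infty(G)$ vanishes outside $\Omega$, and $M\in L^\infty(G\times G)$ agrees with $m(gh^{-1})$ on $U\times V$, then
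\[
\|T_m\|_\w\le2\sqrt2\,\frac{|V|}{|U|}\,\|S_M\|_\w.
\]
\end{enumerate}
\end{theorem}

For $L^p$-norms, Fourier--Schur transference is known on amenable groups \cite{NR,CS} and for compactly supported symbols \cite{PRS,PST}. It fails for general symbols on free groups \cite{GPPW}.

Fix a smooth, radial, radially non-increasing function $\theta$ on $\R^n$ which equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$, and let $\eta(x)=\theta(x)-\theta(2x)$. The next theorem solves the first problem.

\begin{theorem}\label{thm:HMS}
Let $s>n/2$. Let $M$ be a Borel function on $\R^n\times\R^n$ which vanishes on the diagonal, is separately continuous off the diagonal, and satisfies
\[
\sup_{k\in\Z,\ z\in\R^n}\Big(\|\eta\,M(z+2^k\,\cdot\,,z)\|_{H^s}+\|\eta\,M(z,z+2^k\,\cdot\,)\|_{H^s}\Big)\le H.
\]
Then $\|S_M\|_\w\le C_{n,s}H$ on $L^2(\R^n,\mu)$, for every $\sigma$-finite Borel measure $\mu$. In particular, under \eqref{eq:HMS} the multiplier $S_M$ maps $\cS^1(L^2(\R^n))$ boundedly into $\cS^{1,\infty}(L^2(\R^n))$.
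\end{theorem}

We derive this from a result on doubling metric spaces, Theorem \ref{thm:blocks}, whose hypothesis is weak enough to cover \eqref{eq:H}. Theorem \ref{thm:transfer} then returns us to functions.

\begin{theorem}\label{thm:Hormander}
Let $K$ be a tempered distribution on $\R^n$ which is locally integrable away from the origin and satisfies \eqref{eq:H}. Then for every $\ell$, every $F\in L^1\cap L^2(\R^n;\M_\ell)$ and every $t>0$,
\[
t\int_{\R^n}N\big(t;K*F(x)\big)\,dx\le C_nH\int_{\R^n}\|F(x)\|_{\cS^1}\,dx.
\]
\end{theorem}

We do not settle the second problem for kernels $K(x,y)$ which are not of convolution type.

Theorem \ref{thm:transfer} does not require amenability. It therefore gives the endpoint case of the local H\"ormander--Mikhlin theorems of \cite{PRS,CGPT2}, for instance on $SL_n(\R)$.

\begin{theorem}\label{thm:Lie}
Let $G$ be a unimodular Lie group of dimension $n\ge1$, and let $m$ be a compactly supported function of class $C^{[n/2]+1}$ on $G\setminus\{e\}$. Assume that $|\partial^\gamma m(g)|\le C|g|^{-|\gamma|}$ for $|\gamma|\le[n/2]+1$ in a coordinate chart centred at $e$. Then $\|T_m\|_\w<\infty$.
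\end{theorem}

There is also a consequence in the setting of \cite{LS}. Let $\rho$ be the Schr\"odinger representation of $\R^{2n}$, let $\F_W(S)(z)=\tr(\rho(z)^*S)$ be the Fourier--Wigner transform, and let $\F_\sigma$ be the symplectic Fourier transform.

\begin{corollary}\label{cor:FW}
If $K$ is as in Theorem \ref{thm:Hormander} on $\R^{2n}$, then for all $S\in\cS^1(L^2(\R^n))$,
\[
\big\|\F_W^{-1}\big(\F_\sigma(K)\F_W(S)\big)\big\|_{1,\infty}\le C_nH\|S\|_1.
\]
\end{corollary}

Several of our tools are borrowed. The stopping projections are Cuculescu's \cite{Cuc}. The good part of our decomposition and its $L^2$ bound come from \cite{Ran,PR,CCP}, and the Cauchy--Schwarz estimate for off-diagonal terms is modelled on \cite{CCP}. Our partitions are a variant of adjacent dyadic systems \cite{HK}. The new points are that we stop along block diagonal algebras on the Schatten class side, and that we estimate a whole interval of scales in one step, see Lemma \ref{lem:Cuc} c).

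\section{Background}

\subsection{Distribution functions}
For a compact operator, $N(t;x)$ is the number of singular values larger than $t$. For any semifinite trace we have $N(t;x^*)=N(t;x)$ and
\begin{equation}\label{eq:N}
N(s+t;x+y)\le N(s;x)+N(t;y),\qquad N(t;x)\le t^{-p}\|x\|_p^p,
\end{equation}
see \cite{FK}. Hence $\|\cdot\|_{1,\infty}$ is a quasi-norm, and a bound $\|x_k\|_{1,\infty}\le C$ passes to limits in $L^1$ or $L^2$. In particular, a uniform bound on $\|\cdot\|_\w$ is preserved when the symbols converge boundedly almost everywhere.

\subsection{Schur multipliers}
Let $X$ be a separable metric space with a $\sigma$-finite Borel measure $\mu$. For a bounded Borel function $M$ on $X\times X$, the map $S_M$ acts on the Hilbert--Schmidt operators on $L^2(X,\mu;\mathbb C^\ell)$, with norm at most $\sup|M|$. We write $u\cdot v=\sum_lu_lv_l$ for $u,v\in\ell^2$. By choosing a real orthonormal basis, we may also use a separable $L^2$-space with the pairing $\int uv$.

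\begin{lemma}\label{lem:fact}
If $M(x,y)=u(x)\cdot v(y)$ for bounded Borel maps $u,v:X\to\ell^2$, then
\[
\|S_MA\|_1\le\sup\|u\|\,\sup\|v\|\,\|A\|_1.
\]
\end{lemma}
\begin{proof}
Write $A=A'A''$ with $\|A'\|_2\|A''\|_2=\|A\|_1$. Then $S_MA=\sum_l(u_lA')(A''v_l)$, and the Cauchy--Schwarz inequality gives the bound.
\end{proof}

\subsection{Group von Neumann algebras}
Let $\cL(G)$ be the von Neumann algebra generated by the left translations $\lambda(g)$. Let $\tau$ be the product of the Plancherel trace and the usual trace on $\cL(G)\otimes\M_\ell$. The map $f\mapsto L_f$ is unitary from $L^2(G;\M_\ell)$ onto $L^2(\cL(G)\otimes\M_\ell)$. For $G=\R^n$, the Fourier transform identifies this algebra with $L^\infty(\R^n;\M_\ell)$, and $T_m$ with convolution by $\F^{-1}m$.

Integrating the square of the kernel gives an analogue of Moyal's identity. For compact $U\subset G$ and $x\in L^2(\cL(G)\otimes\M_\ell)$,
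\begin{equation}\label{eq:Moyal}
\|1_Ux\|_{\cS^2}^2=\|x1_U\|_{\cS^2}^2=|U|\,\tau(x^*x).
\end{equation}
If $x\in L^1\cap L^2$, write $x=x'x''$ with $\|x'\|_2\|x''\|_2=\|x\|_1$. Then $1_Ux1_V=(1_Ux')(x''1_V)$, so
\begin{equation}\label{eq:Young}
\|1_Ux1_V\|_{\cS^1}\le\sqrt{|U||V|}\,\|x\|_1.
\end{equation}
This estimate takes the place of the Werner--Young inequality.

\subsection{Cuculescu's projections}
Let $\cP_0,\dots,\cP_J$ be countable Borel partitions of $X$, each of which refines the next. Put $\E_kA=\sum_{Q\in\cP_k}1_QA1_Q$. This is the trace preserving conditional expectation onto the algebra $\cN_k$ of operators which are block diagonal for $\cP_k$, and $\cN_0\subset\dots\subset\cN_J$.

Fix a positive $A\in\cS^1$ and $t>0$, and let $A_k=\E_kA$. Starting from $q_{-1}=I$, let $p_k$ be the spectral projection of $q_{k-1}A_kq_{k-1}$ on $(t,\infty)$, and let $q_k=q_{k-1}-p_k$. Then $p_k,q_k\in\cN_k$. We set
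\[
y_k=q_kA_kq_k,\qquad \nu_k=\tr(p_kA),\qquad h_k=\E_{k-1}(p_kA_kp_k),\qquad\Gamma=y_J+\sum_{k=1}^Jh_k,
\]
where $h_k$ is defined for $k\ge1$.

\begin{lemma}\label{lem:Cuc}
The following statements hold.
\begin{enumerate}[a)]
\item $\sum_k\nu_k\le\|A\|_1$, $\ \|h_k\|_1=\nu_k$, and $\rank(I-q_J)\le\|A\|_1/t$.
\item $\E_b\Gamma=y_b+\sum_{k=1}^bh_k$ for $0\le b\le J$, and $\|\Gamma\|_2^2\le2t\|A\|_1$.
\item If $-1\le k<b\le J$, then
\[
\|q_kA_bq_k-y_b\|_1\le3\sum_{k<j\le b}\nu_j.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By construction,
\[
0\le y_k\le tI,\qquad q_{k-1}A_kq_{k-1}=y_k+p_kA_kp_k,\qquad t\rank p_k\le\tr(p_kA_k)=\nu_k.
\]
Since the $p_k$ are mutually orthogonal, this gives a).

Applying $\E_{k-1}$ to the middle identity yields $\E_{k-1}y_k=y_{k-1}-h_k$. As $h_k\in\cN_{k-1}$, the formula for $\E_b\Gamma$ follows by downward induction on $b$. It shows that $\E_k\Gamma-\E_{k-1}\Gamma=y_k-\E_{k-1}y_k$, and
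\[
\|y_k-\E_{k-1}y_k\|_2^2=\|y_k\|_2^2-\|y_{k-1}-h_k\|_2^2\le\|y_k\|_2^2-\|y_{k-1}\|_2^2+2t\nu_k.
\]
Martingale differences are orthogonal, so
\[
\|\Gamma\|_2^2\le\|y_J\|_2^2+2t\sum_k\nu_k\le t\tr(q_JA)+2t\tr((I-q_J)A)\le2t\|A\|_1.
\]

For c), let $p=q_k-q_b$ and $\nu=\sum_{k<j\le b}\nu_j$. Since $p\in\cN_b$, we have $\tr(pA_b)=\nu$, and also $t\rank p\le\nu$. Now
\[
q_kA_bq_k-y_b=pA_bp+q_bA_bp+pA_bq_b.
\]
The first term has trace norm $\nu$. The other two are adjoint to each other, and
\[
\|q_bA_bp\|_1\le\|q_bA_b^{1/2}\|_\infty\|A_b^{1/2}p\|_2\|p\|_2\le t^{1/2}\nu^{1/2}(\nu/t)^{1/2}=\nu.\qedhere
\]
\end{proof}

\section{Weak type estimates for Schatten class operators}

We begin with the transfer principle. The windows are $1_U$ and $1_V$. Their cross-ambiguity function $\langle\lambda(g)1_V,1_U\rangle$ equals $|U|$ on all of $\Omega$, and this is why they can be removed.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
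a) Let $x=L_f$, which is bounded because $f\in L^1$. If $g\in U$ and $gh^{-1}\in\Omega$, then $h\in V$. Hence $1_Ux=1_Ux1_V$.

Let $E\le1_U$ be the spectral projection of $1_Uxx^*1_U$ on $(t^2,\infty)$. It has rank $N(t;1_Ux1_V)$, and $\|(1_U-E)x\|_\infty\le t$. For $s>0$, let $P\in\cL(G)\otimes\M_\ell$ be the spectral projection of $xx^*$ on $(s^2,\infty)$, so that $\tau(P)=N(s;x)<\infty$. The element $z=x^*(xx^*)^{-1}P$, with the inverse taken on the range of $P$, satisfies $xz=P$ and $z^*z\le s^{-2}P$. Using \eqref{eq:Moyal} twice,
\begin{align*}
|U|\tau(P)=\|1_UP\|_{\cS^2}^2&=\|EP\|_{\cS^2}^2+\|(1_U-E)x1_Vz\|_{\cS^2}^2\\
&\le\rank E+t^2s^{-2}|V|\,\tau(P).
\end{align*}
For $s=t\sqrt{2|V|/|U|}$ the last term is half of the left hand side, and a) follows.

b) For $x\in L^1\cap L^2$ we have $1_U(T_mx)1_V=S_M(1_Ux1_V)$. By a) and \eqref{eq:Young},
\[
\|T_mx\|_{1,\infty}\le\frac{2}{|U|}\sqrt{\frac{2|V|}{|U|}}\,\|S_M\|_\w\sqrt{|U||V|}\,\|x\|_1.\qedhere
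\]
\end{proof}

We turn to Schur multipliers. Assume that $(X,d)$ is doubling, so that every ball is covered by $D$ balls of half the radius, and fix $0<\eps\le1$. For $R\ge2r>0$, we call $M$ an \emph{$(r,R)$-block of weight $w$} if the following two conditions hold.
\begin{enumerate}[i)]
\item $M(x,y)=0$ unless $r\le d(x,y)\le R$.
\item Each of the functions $M(x,y)$ and $M(y,x)$ can be written as $u(x)\cdot v(y)$, where $u,v:X\to\ell^2$ are Borel and
\[
\|u(x)\|\le1,\qquad\|u(x)-u(x')\|\le\big(d(x,x')/r\big)^\eps,\qquad\|v(y)\|\le w.
\]
\end{enumerate}
The ratio $R/r$ may be arbitrarily large. This is what allows us to reach \eqref{eq:H}.

\begin{theorem}\label{thm:blocks}
Let $M=\sum_\alpha M_\alpha$ be a countable sum, where $M_\alpha$ is an $(r_\alpha,R_\alpha)$-block of weight $w_\alpha$. If
\begin{equation}\label{eq:packing}
\sum_{\alpha:\ r_\alpha\le\delta\le R_\alpha}w_\alpha\le H\qquad\text{for all }\delta>0,
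\end{equation}
then $\|S_M\|_\w\le C_{D,\eps}H$.
\end{theorem}

\begin{proof}
Constants depend only on $D$ and $\eps$. By \eqref{eq:packing} we have $\sum_\alpha|M_\alpha|\le H$, so we may assume that the sum is finite. Define integers $a_\alpha<b_\alpha$ by
\[
8^{a_\alpha+1}<r_\alpha\le8^{a_\alpha+2},\qquad8^{b_\alpha-1}<R_\alpha\le8^{b_\alpha}.
\]
After rescaling the metric, all $a_\alpha\ge0$. Let $J=\max b_\alpha$.

If $a_\alpha\le j\le b_\alpha$, then $[r_\alpha,R_\alpha]$ meets $[8^{j-1},8^{j+2}]$. Since $R_\alpha\ge2r_\alpha$, it contains one of the twelve powers of two in $[2^{3j-4},2^{3j+7}]$. Thus
\begin{equation}\label{eq:packing2}
\sum_{\alpha:\ a_\alpha\le j\le b_\alpha}w_\alpha\le12H\qquad\text{for all }j.
\end{equation}

\smallskip\noindent\emph{Step 1: Windows and partitions.}
For $1\le k\le J$, let $Z_k$ be a maximal $8^k$-separated subset of $X$. By the doubling property, $Z_k$ can be coloured with a bounded number of colours so that distinct points of the same colour are more than $10\cdot8^k$ apart. Put $\phi_{k,z}(x)=\max\{2-8^{-k}d(x,z),0\}$, and for each colour $c$ let
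\[
\Theta^c_k=\sum_{z\in Z_k\text{ of colour }c}\phi_{k,z}\Big/\sum_{z\in Z_k}\phi_{k,z}.
\]
The denominator is at least $1$, and boundedly many terms are non-zero at any point. Hence $0\le\Theta_k^c\le1$, $\sum_c\Theta_k^c=1$, and $\Theta_k^c$ has Lipschitz constant at most $C8^{-k}$.

Since $8^{b_\alpha}\ge r_\alpha$, the function $\Theta^c_{b_\alpha}(x)M_\alpha(x,y)$ is an $(r_\alpha,R_\alpha)$-block of weight $Cw_\alpha$. Indeed, the new factor is absorbed by $u$ in the first representation and by $v$ in the second. It suffices to treat one colour at a time. We therefore fix $c$, denote these new blocks by $M_\alpha$ again, and normalise so that $H=1$. Now $M_\alpha(x,y)\neq0$ forces $x$ and $y$ to lie in one ball $B(z,3\cdot8^{b_\alpha})$, with $z\in Z_{b_\alpha}$ of colour $c$.

Let $\cP_0$ be a countable Borel partition of $X$ into cells of diameter at most $8$. Suppose that $\cP_{k-1}$ has been constructed, with cells of diameter at most $8^k$. Each cell meets at most one of the balls $B(z,3\cdot8^k)$ with $z\in Z_k$ of colour $c$, as these are at least $4\cdot8^k$ apart. We form $\cP_k$ by merging, for each such ball, all cells which meet it. The cells of $\cP_k$ have diameter at most $8^{k+1}$.

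Thus $M_\alpha$ is supported on pairs in a common cell of $\cP_{b_\alpha}$, and it vanishes on pairs in a common cell of $\cP_{a_\alpha}$. In other words,
\begin{equation}\label{eq:support}
S_{M_\alpha}=S_{M_\alpha}\E_{b_\alpha},\qquad S_{M_\alpha}\E_{a_\alpha}=0.
\end{equation}

\smallskip\noindent\emph{Step 2: Splitting a block into bimodule maps.}
Let $\pi_k$ send each cell of $\cP_k$ to a chosen point of that cell. Put $M_\alpha^{[k]}(x,y)=M_\alpha(\pi_kx,\pi_ky)$ for $0\le k\le a_\alpha$, and put $M_\alpha^{[-1]}=M_\alpha$. For $k \geq 0$, write
\[
M_\alpha^{[k]}(x,y)-M_\alpha(x,y)=\big(M_\alpha(\pi_kx,\pi_ky)-M_\alpha(x,\pi_ky)\big)+\big(M_\alpha(x,\pi_ky)-M_\alpha(x,y)\big).
\]
We have $d(\pi_kx,x)/r_\alpha\le8^{k-a_\alpha}$. By Lemma \ref{lem:fact} and the two representations in ii), each bracket is a Schur multiplier on $\cS^1$ of norm at most $w_\alpha8^{-\eps(a_\alpha-k)}$.

Let $T_{\alpha,k}$ be the Schur multiplier with symbol $M_\alpha^{[k]}-M_\alpha^{[k+1]}$ for $-1\le k<a_\alpha$, and with symbol $M_\alpha^{[a_\alpha]}$ for $k=a_\alpha$. Then
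\begin{equation}\label{eq:pieces}
S_{M_\alpha}=\sum_{k=-1}^{a_\alpha}T_{\alpha,k},\qquad\|T_{\alpha,k}\|_{\cS^1\to\cS^1}\le Cw_\alpha8^{-\eps(a_\alpha-k)}.
\end{equation}
For $k\ge0$, the symbol of $T_{\alpha,k}$ is constant on each product of two cells of $\cP_k$. Hence
\begin{equation}\label{eq:module}
T_{\alpha,k}(qYq)=q\,T_{\alpha,k}(Y)\,q\qquad\text{for all }q\in\cN_k,\ Y\in\cS^1.
\end{equation}

\smallskip\noindent\emph{Step 3: The decomposition.}
Every trace class operator is a combination of four positive ones with no larger norm, so let $A\ge0$. Fix $t>0$ and use the notation of Lemma \ref{lem:Cuc}. By \eqref{eq:support}, $S_{M_\alpha}h_j=0$ for $1\le j\le a_\alpha$. Together with Lemma \ref{lem:Cuc} b), this gives
\[
S_{M_\alpha}(A-\Gamma)=S_{M_\alpha}\big(A_{b_\alpha}-y_{b_\alpha}\big)-\sum_{a_\alpha<j\le b_\alpha}S_{M_\alpha}h_j.
\]
Inserting \eqref{eq:pieces}, we obtain $S_MA=S_M\Gamma+E+B$, where
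\begin{align*}
E&=\sum_\alpha\sum_{k=0}^{a_\alpha}T_{\alpha,k}\big(A_{b_\alpha}-q_kA_{b_\alpha}q_k\big),\\
B&=\sum_\alpha\sum_{k=-1}^{a_\alpha}T_{\alpha,k}\big(q_kA_{b_\alpha}q_k-y_{b_\alpha}\big)-\sum_\alpha\sum_{a_\alpha<j\le b_\alpha}S_{M_\alpha}h_j.
\end{align*}
There is no term with $k=-1$ in $E$ because $q_{-1}=I$.

Since $|M|\le1$, we have $\|S_M\Gamma\|_2^2\le2t\|A\|_1$.

By \eqref{eq:module}, the term of $E$ with index $(\alpha,k)$ vanishes when compressed by $q_k$, and hence when compressed by $q_J\le q_k$. So $q_JEq_J=0$, and
\[
\rank E\le2\rank(I-q_J)\le2\|A\|_1/t.
\]

Finally, \eqref{eq:pieces} and Lemma \ref{lem:Cuc} a), c) yield
\begin{align*}
\|B\|_1&\le C\sum_\alpha w_\alpha\sum_{k=-1}^{a_\alpha}8^{-\eps(a_\alpha-k)}\sum_{k<j\le b_\alpha}\nu_j\\
&\le C\sum_j\nu_j\sum_{\alpha:\ b_\alpha\ge j}w_\alpha\,8^{-\eps\max\{a_\alpha-j,0\}}.
\end{align*}
In the first line, the contribution of the $h_j$ is absorbed by the term $k=a_\alpha$. By \eqref{eq:packing2}, the indices with $a_\alpha\le j\le b_\alpha$ have total weight at most $12$. So do the indices with $a_\alpha=j+l$, for each $l\ge1$. The inner sum is therefore bounded, and $\|B\|_1\le C\|A\|_1$.

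By \eqref{eq:N} we conclude that
\[
N(2t;S_MA)\le t^{-2}\|S_M\Gamma\|_2^2+\rank E+t^{-1}\|B\|_1\le C\|A\|_1/t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HMS}]
We have $M=\sum_{k\in\Z}M_k$, where $M_k(x,y)=\eta(2^{-k}(x-y))M(x,y)$. For each $y$, the function $F_y(x)=M_k(2^kx,y)$ is continuous, and it is a translate of $\eta\,M(y+2^k\,\cdot\,,y)$. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, Fourier inversion gives
\[
M_k(x,y)=\int_{\R^n}\langle\xi\rangle^{-s}e^{2\pi i2^{-k}x\cdot\xi}\cdot\langle\xi\rangle^s\widehat{F_y}(\xi)\,d\xi=:u(x)\cdot v(y).
\]
Here $\|v(y)\|_{L^2}\le CH$ and $\|u(x)\|_{L^2}\le C$. Choose $0<\eps\le1$ with $\eps<s-n/2$. From $|e^{it}-1|\le2|t|^\eps$ we get
\[
\|u(x)-u(x')\|_{L^2}\le C(2^{-k}|x-x'|)^\eps.
\]
The same argument applies to $M_k(y,x)$. Thus $M_k$ is a $(2^{k-1},2^{k+1})$-block of weight $CH$, and Theorem \ref{thm:blocks} applies.

Condition \eqref{eq:HMS} implies the hypothesis with $s=[n/2]+1$ by Leibniz's rule. For Lebesgue measure, the values of $M$ on the diagonal play no role.
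\end{proof}

\begin{remark}
If $f$ is Lipschitz on $\R$, then $(f(x)-f(y))/(x-y)$ satisfies the hypothesis of Theorem \ref{thm:HMS} with $s=1$. We thus recover the weak type bound for divided differences from \cite{CPSZ}.
\end{remark}

\section{Fourier multipliers of weak type}

To apply Theorem \ref{thm:blocks} to convolution operators, we cut a H\"ormander kernel into pieces with compact spectrum. We first decompose into annuli in space. Each annular piece is then cut in frequency at the scales where its $L^1$ modulus of continuity halves.

\begin{lemma}\label{lem:kernel}
Let $K$ be as in Theorem \ref{thm:Hormander}. There are countably many functions $k_\alpha\in L^1(\R^n)$, and numbers $R_\alpha\ge2r_\alpha>0$ and $w_\alpha>0$, with the following properties. We have $\widehat K=\sum_\alpha\widehat{k_\alpha}$ almost everywhere, $\widehat{k_\alpha}(\xi)=0$ unless $r_\alpha\le|\xi|\le R_\alpha$,
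\[
\int|k_\alpha(x)|(1+r_\alpha|x|)\,dx\le w_\alpha,
\]
and \eqref{eq:packing} holds with $C_nH$ in place of $H$.
\end{lemma}

\begin{proof}
Constants depend only on $n$. Let $\Phi=\widehat\theta$ and $\Phi_j=2^{jn}\Phi(2^j\,\cdot\,)$, so that $\theta_j:=\widehat{\Phi_j}=\theta(2^{-j}\,\cdot\,)$. For $a,j\in\Z$, put
\[
K_a=\eta(2^a\,\cdot\,)K,\qquad\Delta_a(y)=\|K_a(\,\cdot-y)-K_a\|_1,\qquad\omega_a(j)=\sup_{|y|\le2^{-j}}\Delta_a(y).
\]

\smallskip\noindent\emph{Step 1: The modulus of continuity.}
Let $\psi$ be the indicator function of $B(0,r/2)$, normalised in $L^1$. By \eqref{eq:H} and Plancherel's theorem,
\begin{equation}\label{eq:size}
\int_{r\le|x|\le2r}|K|\le H+|B(0,2r)|^{1/2}\|K*\psi\|_2\le CH.
\end{equation}
Hence $\|K_a\|_1\le CH$, and $\omega_a(j)$ decreases to $0$ as $j\to\infty$. Since $\Delta_a$ is subadditive, we also have $\omega_a(j)\le2\omega_a(j+1)$. We claim that
\begin{equation}\label{eq:omega}
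\sum_{a\le j}\omega_a(j)\le CH\qquad\text{for all }j.
\end{equation}
The four terms with $a>j-4$ are each at most $2\|K_a\|_1\le CH$. For $a\le j-4$ and $|z|\le2^{1-j}$, the Lipschitz bound for $\eta$ and \eqref{eq:size} give
\[
\Delta_a(z)\le\int\eta(2^ax)|K(x-z)-K(x)|\,dx+C2^{a-j}H.
\]
Here $\sum_{a\le j-4}\eta(2^ax)$ is at most $1$ and vanishes for $|x|<2|z|$. So $\sum_{a\le j-4}\Delta_a(z)\le CH$ by \eqref{eq:H}.

Now average the inequality $\Delta_a(y)\le\Delta_a(z)+\Delta_a(y-z)$ over $|z|\le2^{-j}$. This shows that $\omega_a(j)$ is at most $2^{n+1}$ times the mean of $\Delta_a$ over $B(0,2^{1-j})$. Summing in $a$ proves \eqref{eq:omega}.

\smallskip\noindent\emph{Step 2: The smooth pieces.}
Let $m_a=\widehat K*\Phi_{-a}$, which is the Fourier transform of $\theta(2^a\,\cdot\,)K$. Then $\widehat{K_a}=m_a-m_{a+1}$, and $m_a\to\widehat K$ almost everywhere as $a\to-\infty$. For fixed $\xi\ne0$, the value $\theta_a(\xi)$ is $0$ for small $a$ and $1$ for large $a$. Summation by parts therefore gives
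\begin{equation}\label{eq:split}
\widehat K=\sum_am_a(\theta_a-\theta_{a-1})+\sum_a\widehat{K_a}(1-\theta_a)
\end{equation}
almost everywhere.

The $a$-th term of the first sum is supported in $2^{a-1}\le|\xi|\le2^{a+1}$, and its derivatives of order $\gamma$ are bounded by $C_\gamma H2^{-a|\gamma|}$. It is thus a piece of the required form with $r=2^{a-1}$, $R=2^{a+1}$ and $w=CH$. Every $\delta$ lies in at most three of these intervals.

\smallskip\noindent\emph{Step 3: The rough pieces.}
Fix $a$ with $K_a\neq0$. Let $j_0=a$, and let $j_{l+1}$ be the least $j>j_l$ such that $\omega_a(j)\le\omega_a(j_l)/2$. Put
\[
k_{a,l}=K_a*(\Phi_{j_{l+1}}-\Phi_{j_l}),\qquad r=2^a,\qquad R=2^{j_{l+1}+1}.
\]
Then $\sum_{l\ge0}\widehat{k_{a,l}}=\widehat{K_a}(1-\theta_a)$, and $\widehat{k_{a,l}}$ is supported in $r\le|\xi|\le R$.

Since $\int\Phi=1$ and $\Delta_a(y)\le(1+2^j|y|)\omega_a(j)$, we have $\|K_a*\Phi_j-K_a\|_1\le C\omega_a(j)$. Hence $\|k_{a,l}\|_1\le C\omega_a(j_l)$, which controls the weighted integral over $|x|\le2^{2-a}$.

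If $|x|>2^{2-a}$ and $y\in\supp K_a$, then $1+2^a|x|\le2^{a+2}|x-y|$. So the weighted integral over $|x|>2^{2-a}$ is at most $C2^{a-j_l}\|K_a\|_1$. A translate of $K_a$ by a vector of length $2^{2-a}$ has support essentially disjoint from that of $K_a$, and therefore
\[
2\|K_a\|_1\le\omega_a(a-2)\le2^{j_l-a+2}\omega_a(j_l).
\]
We may thus take $w_{a,l}=C\omega_a(j_l)$.

It remains to check \eqref{eq:packing}. Let $2^j\le\delta<2^{j+1}$. The piece $k_{a,l}$ contributes only if $a\le j$ and $j_{l+1}\ge j-1$. For fixed $a$, let $l$ be the first such index. By the minimality of $j_{l+1}$,
\[
\sum_{l'\ge l}\omega_a(j_{l'})\le2\omega_a(j_l)\le4\omega_a(j_{l+1}-1)\le4\omega_a(j-2)\le16\omega_a(j).
\]
By \eqref{eq:omega}, the sum over $a\le j$ is at most $CH$. This also shows that the resulting series for \eqref{eq:split} converges absolutely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hormander}]
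Take the pieces from Lemma \ref{lem:kernel}. For $\xi,\xi'\in\R^n$, define functions of $x$ by
\[
u(\xi)=\tfrac14\big(|k_\alpha|/w_\alpha\big)^{1/2}e^{-2\pi ix\cdot\xi},\qquad v(\xi')=4\big(w_\alpha|k_\alpha|\big)^{1/2}\operatorname{sgn}(k_\alpha)\,e^{2\pi ix\cdot\xi'}.
\]
Then $\widehat{k_\alpha}(\xi-\xi')=u(\xi)\cdot v(\xi')$, with $\|u\|\le1$ and $\|v\|\le4w_\alpha$. Since $|e^{it}-1|^2\le2|t|$,
\[
\|u(\xi)-u(\xi')\|^2\le\frac{\pi|\xi-\xi'|}{4w_\alpha}\int|k_\alpha(x)||x|\,dx\le\frac{|\xi-\xi'|}{r_\alpha}.
\]
The transposed symbol is handled by replacing $k_\alpha(x)$ with $k_\alpha(-x)$. So $\widehat{k_\alpha}(\xi-\xi')$ is an $(r_\alpha,R_\alpha)$-block of weight $4w_\alpha$, with $\eps=1/2$.

Let $k$ be any finite sum of the $k_\alpha$. By Theorem \ref{thm:blocks}, the Schur multiplier with symbol $\widehat k(\xi-\xi')$ satisfies $\|\cdot\|_\w\le C_nH$. Moreover, $\widehat k$ is supported in a closed ball $\Omega$ centred at the origin. We apply Theorem \ref{thm:transfer} b) with $U$ a ball so large that $|V|\le2|U|$, and obtain
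\begin{equation}\label{eq:finite}
\|T_{\widehat k}\|_\w\le C_nH.
\end{equation}
The finite sums $\widehat k$ converge to $\widehat K$ boundedly almost everywhere, so the same bound holds for $T_{\widehat K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}]
Let $W$ be the given chart, viewed as a subset of $\R^n$. Choose $\chi\in C_c^\infty(W)$ equal to $1$ near $e$, with support so small that $(\supp\chi)(\supp\chi)^{-1}\subset W$. Then choose compact neighbourhoods $\Omega$ and $U$ of $e$ such that $\chi=1$ on $V=\Omega^{-1}U$.

Assume first that $m$ is supported in $\Omega$, and let $M(g,h)=\chi(g)\chi(h)m(gh^{-1})$. On $\supp\chi\times\supp\chi$ the map $(g,h)\mapsto gh^{-1}$ is smooth, and $|gh^{-1}|$ is bounded and comparable to $|g-h|$. By the chain rule, $M$ satisfies \eqref{eq:HMS}. Theorem \ref{thm:HMS}, with $\mu$ the Haar measure on $W$, gives $\|S_M\|_\w<\infty$. Hence $\|T_m\|_\w<\infty$ by Theorem \ref{thm:transfer} b).

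In general, a smooth partition of unity writes $m$ as a finite sum of functions $m_l(g_l^{-1}\,\cdot\,)$, where each $m_l$ is supported in $\Omega$ and satisfies the hypothesis. The corresponding multiplier is $x\mapsto\lambda(g_l)T_{m_l}(\lambda(g_l)^*x)$. Multiplication by a unitary does not change distribution functions, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FW}]
Write $S^z=\rho(z)S\rho(z)^*$. For $k\in L^1(\R^{2n})$, Werner's convolution $k\star S=\int k(z)S^z\,dz$ satisfies $\F_W(k\star S)=\F_\sigma(k)\F_W(S)$, see \cite{Wer,LS}.

Let $k$ be a finite sum as in \eqref{eq:finite}. By compressing to finite matrices, that estimate extends to $\cS^1$-valued functions. For a ball $B$, let
\[
F(z)=1_B(z)S^{-z},\qquad F'(z)=1_B(z)(k\star S)^{-z}.
\]
As the radius of $B$ tends to infinity,
\[
\|k*F-F'\|_1\le\|S\|_1\int|k(z)|\,|B\triangle(B+z)|\,dz=o(|B|).
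\]
By \eqref{eq:N} and \eqref{eq:finite},
\[
|B|\,N(2t;k\star S)=N(2t;F')\le t^{-1}\big(C_nH|B|\,\|S\|_1+o(|B|)\big).
\]
Thus $\|k\star S\|_{1,\infty}\le C_nH\|S\|_1$. The functions $\F_\sigma(k)$ converge to $\F_\sigma(K)$ boundedly almost everywhere, and $\F_W$ is unitary from $\cS^2$ to $L^2(\R^{2n})$. We may therefore pass to the limit.
\end{proof}

\end{document}
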